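# Universality of loop models on random maps of all topologies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical behavior of the $O(\mathfrak n)$ loop model on random maps for every finite set of nonnegative face weights, assuming neither exact solvability nor convexity. Except at one borderline value of $\mathfrak n$, the model lies in one of seven universality classes, whose exponents are given by the two branches of the KPZ relation. If some face has odd degree, we obtain the asymptotic number of maps of any genus with one or more boundaries. The constants are computed by the topological recursion on a curve which depends only on the class. If all degrees are even, we obtain the asymptotics of disks. We also prove that the dense and dilute phases exist far beyond the solvable models.

## 1 Introduction

Maps carrying self-avoiding loops, with a weight $\mathfrak n$ per loop, are a basic discrete model of conformal matter coupled to two-dimensional gravity [GK89, KS92]. According to [KPZ88, Dav88, DK89], the weighted number of such maps with genus $g$, $n$ boundaries and $v$ vertices should behave as
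$$C\,(u^*)^{-v}\,v^{(2-\gamma)(g-1)+n-1}.\tag{1.1}$$
The exponent $\gamma$ should be insensitive to the shapes and weights of the faces. Without loops, this goes back to [BC86]. With loops, the results we know rest on an exact solution, which exists only for special weights. The main cases are loops crossing triangles, possibly with a bending energy [EK95, BE11, BBG12b, BBD23, BGF16], and rigid loops on quadrangulations [BBG12a, Bud18].

Borot, Eynard and Orantin [BEO15] proved that, for arbitrary weights, the topological recursion of [EO07] computes all topologies from disks and cylinders. (See [BGM26] for a bijective approach to the recursion for maps.) Disks and cylinders, however, solve a non-local equation with no explicit solution. In [BEO15, §5.7], as in [BBG12a], the exponents are found by inserting a power law in this equation, and (1.1) is derived from assumed scaling forms. The article [BEO15] ends by asking what happens when the interaction is not strictly convex.

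In this article we prove (1.1) for arbitrary weights, and we answer that question for loop models. The results are stated in Section 2. The proof has four parts.

- Below the critical point, the interaction is automatically strictly convex on the cut. At the critical point, convexity can fail in at most one direction (Section 3).
- After a change of coordinate, every model is a compact perturbation of the model on triangles. The resulting linear problem is always invertible, provided we prescribe the behavior at the edge of the cut instead of the total mass (Section 4).
- Positivity shows that the leading coefficients of the critical expansion do not vanish. This gives the planar exponents (Section 5), and the recursion gives all other topologies (Section 6).
- The construction is stable under perturbation, which gives the phase diagram (Section 7).

When convexity fails, we find the dual exponents predicted for touching surfaces in [DDSW90, Dur94, Kle95]. Section 8 lists what remains open.

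## 2 The model and the results

### 2.1 Maps with loops and tubes

We use the one-color model of [BEO15, §5.1]. Fix $\mathfrak n>0$ and polynomials with nonnegative coefficients
$$t(x)=\sum_{k\ge3}\frac{t_k}{k}x^k,\qquad H(x,y)=\sum_{i,j} h_{ij}x^iy^j\neq0,\qquad P(x,y),$$
where $H$ and $P$ are symmetric and vanish at the origin.

A vertex has weight $u$, a loop has weight $\mathfrak n$, and an unvisited face of degree $k$ has weight $t_k$. A face crossed by a loop, with $i$ uncrossed edges on one side and $j$ on the other, has weight $h_{ij}$. The faces along a loop form an annular face, or tube. The polynomial $P$ allows additional tubes, and $P=0$ is the pure loop model. The generating series of tubes is
$$\mathcal R(x,y)=-\mathfrak n\ln\big(1-H(x,y)\big)+P(x,y)=\sum_{k,l}r_{kl}x^ky^l .$$
Define $x_c>0$ by $H(x_c,x_c)=1$, and put $V(x)=x^2/2-t(x)$.

Let $F^g_{\boldsymbol\ell}(u)$ count connected maps of genus $g$ with $n$ rooted, unvisited boundaries of lengths $\boldsymbol\ell=(\ell_1,\dots,\ell_n)$. Equivalently, $\sum_g(N/u)^{2-2g-n}F^g_{\boldsymbol\ell}$ is the joint cumulant of the power sums of degrees $\ell_1,\dots,\ell_n$ for the formal measure
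$$\prod_{i<j}(x_i-x_j)^2\prod_{i,j}e^{\mathcal R(x_i,x_j)/2}\prod_{i=1}^Ne^{-NV(x_i)/u}\,dx_i .$$

Let $\mathsf d$ be the greatest common divisor of the $k-2$ with $t_k>0$ and the $k+l$ with $r_{kl}>0$. By Euler's formula, $[u^v]F^g_{\boldsymbol\ell}$ vanishes unless
$$2v\equiv 2(2-2g-n)+\textstyle\sum_i\ell_i \pmod{\mathsf d}.\tag{2.1}$$
We call the model *odd* or *even* according to the parity of $\mathsf d$.

### 2.2 The limit curves

With $\iota$ the local involution, the topological recursion reads
$$\omega^g_n(z_0,I)=\sum_{\alpha}\operatorname*{Res}_{z\to\alpha}\frac{\frac12\int_{\iota z}^z\omega_2^0(z_0,\cdot)}{\omega_1^0(z)-\omega_1^0(\iota z)}\Big[\omega^{g-1}_{n+1}(z,\iota z,I)+{\sum_{h,J}}'\omega^h_{|J|+1}(z,J)\,\omega^{g-h}_{n-|J|}(\iota z,I\setminus J)\Big].\tag{2.2}$$
Here $\alpha$ runs over the ramification points, and the prime excludes $\omega_1^0$. The sign is the one for which the Gaussian model gives positive counts.

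For $0<b\le\frac12$ and $\beta,\beta'\in\{-b,b\}$, we apply (2.2) at the single point $\theta=0$, with $\iota\theta=-\theta$, to
$$\omega_1^{0*}=-\sin\big((1+\beta)\theta\big)\sin\theta\,d\theta,\qquad \omega_2^{0*}=-\partial_\theta\Big(\frac{\cos((1-\beta')(\theta-\theta'))}{\sin(\theta-\theta')}\Big)d\theta\,d\theta'.\tag{2.3}$$
The first form is the scaling curve of the triangular model [KS92]. For $2g-2+n>0$ we set
$$\mathsf t_{g,n}=\operatorname*{Res}_{\theta_1,\dots,\theta_n\to0}\ \omega_n^{g*}\prod_i\sin(b\theta_i).$$

### 2.3 Results

**Theorem 2.1.** *Consider any odd model with $\mathfrak n\neq2$. There exist $u^*,a>0$, a number $b\in(0,\frac12]$ with $b=\frac12$ or $2\cos\pi b=\mathfrak n$, and $\beta,\beta'\in\{\pm b\}$ with $(\beta,\beta')\ne(-\frac12,\frac12)$, such that the following holds. Put*
$$\gamma=\frac{-2\beta'}{2+\beta-\beta'},\qquad \mathsf e=(2-\gamma)(g-1)+n.$$

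*(i) $F^0_\ell(u^*)\sim C\,a^\ell\,\ell^{-2-\beta}$ as $\ell\to\infty$, with $C>0$.*

*(ii) For all $g\ge0$, $n\ge1$ and $\ell_i\ge1$, as $v\to\infty$ subject to (2.1),*
$$[u^v]F^g_{\boldsymbol\ell}\sim C^g_{\boldsymbol\ell}\,(u^*)^{-v}\,v^{\mathsf e-1},\qquad C^g_{\boldsymbol\ell}>0.$$

*(iii) There are constants $\kappa,\kappa_\ell>0$ such that, whenever $2g-2+n>0$,*
$$C^g_{\boldsymbol\ell}=\mathsf d\,\frac{\mathsf t_{g,n}}{\Gamma(\mathsf e)}\,\kappa^{g-1}\prod_i\kappa_{\ell_i}.$$

The seven classes are listed below. In the first four rows, $\mathfrak n=2\cos\pi b$.

| class | $(\beta,\beta')$ | $\gamma$ |
|---|---|---|
| dense | $(-b,b)$ | $-b/(1-b)$ |
| dilute | $(b,b)$ | $-b$ |
| dual dense | $(-b,-b)$ | $b$ |
| dual dilute | $(b,-b)$ | $b/(1+b)$ |
| pure gravity | $(\frac12,\frac12)$ | $-1/2$ |
| dual pure gravity | $(\frac12,-\frac12)$ | $1/3$ |
| branched polymers | $(-\frac12,-\frac12)$ | $1/2$ |

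For $\mathfrak n>2$, only the last three are possible. The two signs of $\beta'$ give the two roots of the KPZ relation $\mathfrak c=1-6\gamma^2/(1-\gamma)$, with central charge $\mathfrak c=1-6\beta^2/(1+\beta)$.

**Theorem 2.2.** *Fix $0<\mathfrak n<2$.*

*(i) Among odd models of bounded degree, the dense ones form an open set.*

*(ii) Let $P=0$, and let $t\neq0$ and $H$ be arbitrary with $h_{10}>0$. Fix $\lambda_2$ large enough. The model $(\lambda_1t,\lambda_2H)$ is dense for small $\lambda_1$ and pure gravity for large $\lambda_1$. It is dilute at every boundary point of the set of dense $\lambda_1$.*

*(iii) The model $t=0$, $H=x+y$, $P=\lambda xy$ is dense for small $\lambda$ and a branched polymer for large $\lambda$. It is dual dense at every boundary point of the set of dense $\lambda$.*

**Theorem 2.3.** *Consider any even model. Put $\tilde{\mathfrak n}=2\mathfrak n$ if $H(x,-y)=H(x,y)$, and $\tilde{\mathfrak n}=\mathfrak n$ otherwise. Redefine $\mathsf d$ using only the $r_{kl}$ with $k,l$ even. If $\tilde{\mathfrak n}\neq2$, then (i) and (ii) of Theorem 2.1 hold for disks of even perimeter, with $\tilde{\mathfrak n}$ in place of $\mathfrak n$.*

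This covers the general loop model on quadrangulations of [BBG12a].

Until §7.3 the model is odd. A star denotes a value at $u^*$. We write $X\approx Y$ when $X/Y$ has a finite positive limit, and $X\asymp Y$ when it stays between two positive constants.

## 3 The planar equation

### 3.1 The gasket

For parameters $S,c$ and a function $f$, put
$$x(z)=S+c(z+z^{-1}),\qquad a_\pm=S\pm2c,\qquad f_j=[z^j]f(x(z)).$$
We write $f'_j$ for $(f')_j$, so that $jf_j=c(f'_{j-1}-f'_{j+1})$.

Put $F_\ell=F^0_\ell$ and $F_0=u$. The gasket decomposition [BBG12a], [BEO15, §5.3.2] states that $F_\ell$ counts ordinary planar maps in which a face of degree $k$ has weight $k[x^k]U$, where
$$U(x)=t(x)+\sum_{k,l}r_{kl}x^kF_l.\tag{3.1}$$
We use the classical solution of that problem, see [BBG12b, §6] and [Eyn16, Ch. 3]. There are series $S$ and $c^2$ with nonnegative coefficients such that
$$S=U'_0,\qquad c^2=u+cU'_1,\tag{3.2}$$
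$$F_\ell=u\,(x^\ell)_0+\sum_{j\ge1}j\,(U-x^2/2)_j\,(x^\ell)_j.\tag{3.3}$$
Moreover, at fixed $U$, the derivative of $F_\ell$ in the vertex weight is $(x^\ell)_0$.

Since the model is odd, $S\neq0$. Set $M_\pm=1-U''_0\mp U''_1$. Differentiating (3.2) at fixed $U$ gives
$$cM_\pm\,da_\pm=\pm du.\tag{3.4}$$
Let $u^*$ be the radius of convergence of $c^2$.

**Lemma 3.1.** *We have $0<u^*<\infty$. For $0<u\le u^*$, the series $S,c^2,F_\ell$ converge, $a_+\le x_c$, and $0\le M_+<M_-$. The $F_\ell$ are the moments of a positive measure $\mu$ on $[a_-,a_+]$.*

*For $u<u^*$ we have $a_+<x_c$ and $M_+>0$, and the density of $\mu$ is asymptotic to $\pi^{-1}M_\pm\sqrt{c\,|x-a_\pm|}$ at the edges. At $u^*$, for small $\epsilon$,*
$$\mu^*\big([a_+^*-\epsilon,a_+^*]\big)\ge C\epsilon^{5/2}.\tag{3.5}$$

**Proof.** Coefficientwise, $F_\ell\le u(x^\ell)_0$. Substituting this bound in (3.1)–(3.2) gives a majorant system for $(S,c^2)$, to which the implicit function theorem applies at the origin. Hence $u^*>0$.

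Suppose that $c^2$ converges at $u$. By (3.2) and positivity, so do $S$ and the face weights, and $U(x)$ converges for $|x|<a_+$. Freeze $U$, and let the vertex weight $u'$ run through $(0,u)$. Since $a_+$ increases, (3.4) gives $M_+>0$. Also $M_-=M_++2U''_1>M_+$, so the intervals $[a_-,a_+]$ are nested.

The numbers $(x^\ell)_0$ are the moments of the arcsine law of $[a_-,a_+]$. So $\mu$ is the integral over $u'$ of these laws. In particular $\lim F_\ell^{1/\ell}=a_+$, and (3.1) forces $a_+\le x_c$.

Thus $u\le c^2\le x_c^2/4$. Hence $u^*$ is finite, and everything converges at $u^*$ by monotonicity. The strict inequalities for $u<u^*$ follow from strict monotonicity in $u$. The edge behavior follows from the arcsine representation and (3.4).

Finally, freeze $U=U^*$. Then $1-M_+$ is a series in $S,c$ with nonnegative coefficients which involves both variables, so $M_+\ge C(a_+^*-a_+)$. By (3.4), the set of $u'$ with $a_+>a_+^*-\epsilon/2$ has length at least $C\epsilon^2$. Each corresponding arcsine law gives mass at least $C\sqrt\epsilon$ to the interval in (3.5). ∎

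### 3.2 Convexity and positivity

All measures below have a density in $L^{1+\epsilon}$ for some $\epsilon>0$. For a measure $\nu$ on $[a_-,a_+]$, put
$$\mathcal L\nu(x)=-\int\big(2\ln|x-y|+\mathcal R(x,y)\big)d\nu(y).$$
We study the problem
$$\mathcal L\nu=\psi+\text{constant on }(a_-,a_+),\qquad \nu\text{ has mass }m.\tag{3.6}$$

Write $x=S+2c\cos\vartheta$ and $\hat\nu_j=\int\cos(j\vartheta)\,d\nu$. Let $\mathcal R_{ij}=[z^iz'^j]\,\mathcal R(x(z),x(z'))$. These numbers are positive, because $S>0$ and some $r_{kl}$ with $k,l$ arbitrarily large are positive. The sum $\sum_j\mathcal R_{ij}$ is finite even if $a_+=x_c$, because the singularity of $\mathcal R$ is logarithmic.

The vector $\mathsf a=(2\hat\nu_j/\sqrt j)_{j\ge1}$ lies in $\ell^2$, by the Hausdorff–Young and Hölder inequalities. By the Fourier series of $\ln|\cos\vartheta-\cos\vartheta'|$, problem (3.6) is equivalent to
$$\mathsf a=\mathsf M\mathsf a+\mathsf s,\qquad \mathsf M_{ij}=\sqrt{ij}\,\mathcal R_{ij},\qquad \mathsf s_j=\sqrt j\,(\psi_j+m\mathcal R_{j0}).\tag{3.7}$$

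Suppose that $a_+<x_c$ and that $\psi$ is holomorphic near the cut. With $\Psi=\psi+\int\mathcal R(\cdot,y)d\nu(y)$, equation (3.7) says
$$\langle\nu,f\rangle=mf_0+\sum_{j\ge1}j\Psi_jf_j.\tag{3.8}$$
The density of $\nu$ with respect to $d\vartheta/\pi$ takes at the two edges the values
$$e_\pm(\nu)=\sum_{j\in\mathbb Z}(\pm1)^j\hat\nu_j=m+c(\Psi'_1\pm\Psi'_0).$$
So (3.2)–(3.3) say that $\mu$ solves (3.6) with $\psi=-V$ and $m=u$, and that $e_\pm(\mu)=0$.

When we differentiate (3.8) at fixed $m,\Psi,f$, the sums telescope and give
$$\partial_{a_\pm}\Big(mf_0+\sum_{j\geq1} j\Psi_jf_j\Big)=\pm\tfrac12\,e_\pm(\nu)\,(f'_1\pm f'_0).\tag{3.9}$$
For $\nu=\mu$ this vanishes. Hence, for $u<u^*$, the derivative $\phi=\partial_u\mu$ solves (3.6) with $\psi=0$ and $m=1$.

**Lemma 3.2.** *We have $\|\mathsf M\|<1$ for $u<u^*$, and $\|\mathsf M\|\le1$ at $u^*$. Let $u\le u^*$, and let $\nu$ solve (3.6).*

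*(i) If $\psi=0$, then $\nu$ is a multiple of a measure with all $\hat\nu_j\ge0$.*

*(ii) If $\psi=x^\ell$ with $\ell\ge1$, and $m=0$, then all $\hat\nu_j\ge0$.*

*In both cases, if the density of $\nu$ in $\vartheta$ is continuous and vanishes at $\vartheta=0$, then $\nu=0$.*

**Proof.** For $u<u^*$, the operator $\mathsf M$ is compact and symmetric with positive entries. So $\|\mathsf M\|$ is an eigenvalue with a positive eigenvector. For $\nu=\phi$ we have $\mathsf a_j=\sqrt j\,(\partial_uU)_j\ge0$ and $\mathsf s_j>0$. Pairing (3.7) with the eigenvector gives $\|\mathsf M\|<1$. Monotone convergence gives the bound at $u^*$.

In (i) we may assume $m\in\{0,1\}$, so that $\mathsf s\ge0$ in both cases. If $\mathsf v$ is an eigenvector with eigenvalue $\pm1$, then $|\mathsf v|$ is an eigenvector with eigenvalue $1$.

Suppose first that $1$ is an eigenvalue. It is then simple, with a positive eigenvector. Pairing (3.7) with this vector gives $\mathsf s=0$. So we are in case (i) with $m=0$, and $\mathsf a$ is a multiple of the eigenvector. Otherwise $\mathsf M^k\to0$ strongly, and $\mathsf a=\sum_k\mathsf M^k\mathsf s\ge0$.

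The last assertion holds because a continuous function with nonnegative Fourier coefficients has its maximal modulus at $0$. ∎

For $u<u^*$, let $\mathcal G\psi$ be the unique solution of (3.6) with $m=0$. The operator $\mathcal G$ is symmetric. By (3.9), $F^0_{\ell,\ell'}=\langle\mathcal Gx^{\ell'},x^\ell\rangle$. Lemma 3.2 gives
$$|e_-(\nu)|\le e_+(\nu)\qquad\text{for }\nu=\phi\text{ and }\nu=\mathcal Gx^\ell.\tag{3.10}$$

### 3.3 Variations of the cut

The next formula is of Rauch type.

**Lemma 3.3.** *Near their values at some $u<u^*$, regard $a_\pm$ and $m$ as free parameters in (3.6). Then*
$$\partial_{a_\pm}\langle\nu,f\rangle=\pm\frac{e_\pm(\nu)\,e_\pm(\mathcal Gf)}{2c}.\tag{3.11}$$
*For $\psi=-V$, at the point $\nu=\mu$,*
$$de_\pm(\nu)=e_\pm(\phi)\,dm\mp cM_\pm\,da_\pm.\tag{3.12}$$
*In particular $cM_\pm\,\partial_ua_\pm=\pm e_\pm(\phi)$.*

**Proof.** Differentiate (3.8) with the fixed test function $\tilde f=f+\int\mathcal R(\cdot,y)\,d(\mathcal Gf)(y)$. By the symmetry of $\mathcal R$, the variation of $\Psi$ contributes $\partial_{a_\pm}\langle\nu,\tilde f-f\rangle$. The remaining term is (3.9) for $\tilde f$, which is the right side of (3.11).

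At $\nu=\mu$, formula (3.11) shows that $\Psi$ is stationary in $a_\pm$. The computation which gave (3.4) then gives (3.12). ∎

### 3.4 The rest of the circle of convergence

**Lemma 3.4.** *Let $0<|u_0|\le u^*$ and $(u_0/u^*)^{\mathsf d}\neq1$. Then $S$, $c$, $U$ and $F_\ell$ extend holomorphically to a neighborhood of $u_0$. There, $cM_\pm\ne0$ and $\|\mathsf M\|<1$, and $U$ is holomorphic on a disk $|x|<r$ with $|S|+2|c|<r<x_c$.*

**Proof.** We first show that $|c(u_0)|<c^*$. Suppose not, and put $\chi=u_0/u^*$. Say that a series has phase $\chi'$ if $\chi^v=\chi'$ for each of its monomials $u^v$. Then $c^2$ has phase $\chi$.

All terms of (3.2) have nonnegative coefficients. It follows that $S$ has a phase $\zeta$ with $\zeta^2=\chi$, and that $[x^k]U$ has phase $\zeta^{2-k}$ for $k\ge1$. The series $F_l$ has the same monomials as $u(x^l)_0$, so it has phase $\zeta^{l+2}$. Now (3.1) gives $\zeta^{\mathsf d}=1$, a contradiction.

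By (3.2), also $|S(u_0)|<S^*$ and $c(u_0)\neq0$. Therefore $|1-M_\pm(u_0)|<1-M_+^*\le1$. Moreover $\mathsf M(u_0)$ is dominated entrywise by $\mathsf M(u')$ for some real $u'<u^*$.

Take $r$ between $|S|+2|c|$ and $a_+^*$. View (3.1)–(3.3) as equations for $(S,c,U)$, with $U$ bounded and holomorphic on $|x|<r$. Their linearization is Fredholm of index $0$. For an element of its kernel, (3.9) shows that the variation of $U$ gives a fixed vector of $\mathsf M$, so this variation is zero. Then $M_\pm da_\pm=0$, so the kernel is trivial. The implicit function theorem applies. ∎

## 4 Reduction to the triangular model

### 4.1 A normal form

We say that there is *contact* if $a_+^*=x_c$. Put $\mathfrak n_*=\mathfrak n$ in that case, and $\mathfrak n_*=0$ otherwise. On the positive half-line, define
$$\mathcal L_0\nu(\xi)=-\int\big(2\ln|\xi-\eta|-\mathfrak n_*\ln(\xi+\eta)\big)d\nu(\eta).$$

**Lemma 4.1.** *There is a real, decreasing, holomorphic coordinate $\xi$ near $[a_-^*,a_+^*]$, with $\xi(a_+^*)=0$, in which $\mathcal L=\mathcal L_0-\mathcal K$. Here $\mathcal K$ is an integral operator with a symmetric kernel $K$, holomorphic near the whole square $[a_-^*,a_+^*]^2$. Moreover, $\mathfrak n_*\le2$.*

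**Proof.** Without contact, take $\xi=a_+^*-x$ and $K=\mathcal R$.

With contact, $|a_-^*|<x_c$, so $1-H$ vanishes on the square only at $(x_c,x_c)$. Near this point its zero set is the graph of a holomorphic involution $\varsigma$ with $\varsigma'(x_c)=-1$. We need a coordinate along the *whole* cut which satisfies $\xi\circ\varsigma=-\xi$ near $x_c$.

Using a radial cutoff of small radius, interpolate between $(\varsigma(x)-x)/2$ near $x_c$ and $x_c-x$ elsewhere. This gives a quasiconformal diffeomorphism $\Phi_1$ of $\mathbb C$ which commutes with complex conjugation. Restrict the Beltrami coefficient of $\Phi_1^{-1}$ to the right half-plane, and extend it as an even function. It vanishes near $0$.

Let $\Phi_2$ be the solution of the corresponding Beltrami equation which fixes $0,1,\infty$ [AB60]. By uniqueness, $\Phi_2$ is real and odd. So $\xi=\Phi_2\circ\Phi_1$ is holomorphic and injective near $(-\infty,x_c]$, and $\xi\circ\varsigma=-\xi$ near $x_c$. With $\eta=\xi(y)$,
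$$K=2\ln\frac{x-y}{\eta-\xi}-\mathfrak n\ln\frac{1-H(x,y)}{\xi+\eta}+P(x,y).$$
Both quotients are holomorphic and positive on the square. By [AB60], the construction is continuous in $H$.

For a smooth real $\nu$ of mass $0$, we have $\langle\nu,\mathcal L\nu\rangle=\langle\mathsf a,(1-\mathsf M)\mathsf a\rangle\ge0$. Take for $\nu$ the difference of two dilates of a fixed bump in $\xi$ of mass $1$, at scales $\epsilon$ and $\epsilon^2$. Then $\langle\nu,\mathcal L\nu\rangle=(2-\mathfrak n_*)\ln(1/\epsilon)+O(1)$. Hence $\mathfrak n_*\le2$. ∎

From now on $\mathfrak n\neq2$. We define $b\in(0,\frac12]$ by $\mathfrak n_*=2\cos\pi b$.

### 4.2 The reference equation

We use a form of the elliptic solution of [EK95]. Parametrize the cut by
$$\xi(\sigma)=A\sum_{j\in\mathbb Z}\frac1{\cosh(\sigma+2jT)},\qquad 0\le\sigma\le T.$$
This is a rescaled Jacobi function $\mathrm{dn}$. It is even and $2T$-periodic, and $\xi(\sigma+i\pi)=-\xi(\sigma)$. It maps the cylinder $0<\operatorname{Im}\sigma<\pi$ bijectively onto the sphere minus the cut and its negative.

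The points $\sigma=0$ and $\sigma=T$ correspond to $a_-$ and $a_+$. As $u\uparrow u^*$, we have $T\to\infty$ and $A\to A^*$, the $\xi$-coordinate of $a_-^*$. We allow $T=\infty$, which describes the critical cut.

A subscript $T$ denotes the sum over all translates by $2T\mathbb Z$. Put
$$w(\sigma)=\frac{\sinh((1-b)\sigma)}{\sinh\sigma},\qquad \mathsf k(\sigma,s)=\frac{w_T(\sigma-s)+w_T(\sigma+s)}{2\pi\sin\pi b}.$$
As a function of $\sigma$, $\mathsf k$ is even and satisfies
$$D(\sigma+i\pi)+D(\sigma-i\pi)=\mathfrak n_*D(\sigma).\tag{4.1}$$

**Lemma 4.2.** *Let $-\pi<\operatorname{Im}s\le0$ and $\eta=-\xi(s)$. The measure $\nu=\mathsf k(\sigma,s)d\sigma$ on $[0,T]$ has mass $1/(2-\mathfrak n_*)$, and $\partial_\xi\mathcal L_0\nu=1/(\eta-\xi)$ on the cut.*

**Proof.** The mass follows from $\int_{\mathbb R}w=\pi\cot(\pi b/2)$.

By continuity we may assume $\operatorname{Im}s<0$. Fix $\xi$ in the cut, and put $Q(\sigma)=1/(\xi-\xi(\sigma))$. By (4.1), with integrals over one period,
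$$\partial_\xi\mathcal L_0\nu=-\frac12\sum_\pm\Big(\int_{\mathbb R\pm i0}-\int_{\mathbb R\pm i\pi}\Big)\mathsf k\,Q\,d\sigma=-2\pi i\sum_{0<\operatorname{Im}\sigma<\pi}\operatorname{Res}\,(\mathsf k\,Q).$$
The only pole is at $s+i\pi$. There $\mathsf k$ has residue $-i/2\pi$, and $Q=1/(\xi-\eta)$. ∎

Fix a small simply connected neighborhood $\Omega$ of $[0,A^*]$. Let $\mathcal B$ be the Banach space of bounded holomorphic functions on $\Omega$. Fix a positively oriented loop in $\Omega$ around $[0,A^*]$ which crosses the negative axis once. Under $s\mapsto-A^*/\cosh s$, it lifts to a compact arc $\mathcal C$ in $-\pi<\operatorname{Im}s\le0$, with opposite real endpoints. For $A$ near $A^*$ and $T$ large, $-\xi(\mathcal C)$ is still a closed loop in $\Omega$ around the cut.

For $\mathbf f=(m,f)\in\mathbb C\oplus\mathcal B$, let $\mathcal N\mathbf f$ be the measure $D(\sigma)d\sigma$ on $[0,T]$, where
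$$D(\sigma)=(2-\mathfrak n_*)\,m\,\mathsf k\big(\sigma,-\tfrac{i\pi}2\big)-\frac1{2\pi i}\int_{\mathcal C}f(-\xi(s))\,\partial_s\mathsf k(\sigma,s)\,ds.\tag{4.2}$$
The value $s=-i\pi/2$ corresponds to $\eta=\infty$. By Lemma 4.2 and Cauchy's formula, $\mathcal N\mathbf f$ has mass $m$, and $\mathcal L_0\mathcal N\mathbf f=f+$ constant. It is the only such measure, because $\mathcal L_0$ is positive definite on measures of mass $0$ [BEO15, Lemma A.1].

### 4.3 Dependence on the cut

Put
$$p=e^{-2bT},\qquad q=e^{-2(1-b)T},\qquad E\mathbf f=e^{bT}D(T).$$
In what follows, $\lambda$ runs over $b,\ 2-b,\ 2+b,\ 4-b,\ 4+b,\dots$ Let $s_0=\max_{\mathcal C}|\operatorname{Re}s|$.

**Lemma 4.3.** *For $s_0<\operatorname{Re}\sigma<2T-s_0$,*
$$D(\sigma)=\sum_\lambda\alpha_\lambda(\mathbf f)\,\frac{\cosh\lambda(T-\sigma)}{2\sinh\lambda T}.\tag{4.3}$$
*The linear forms $\alpha_\lambda$ are holomorphic in $(A,e^{-2T})$ and have norm $O(\lambda e^{\lambda s_0})$.*

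*The forms $E$ and $\mathbf f\mapsto D(0)$, and the operator $\mathcal N$ from $\mathbb C\oplus\mathcal B$ to the dual of $\mathcal B$, extend holomorphically in $(A,p,q)$ to a neighborhood of $(A^*,0,0)$. At $p=q=0$ we have $E=\alpha_b$, and $D(0)$ and $\mathcal N$ take their values for $T=\infty$.*

**Proof.** For $\operatorname{Re}\sigma>0$ we have $w(\sigma)=\sum_\lambda\pm e^{-\lambda\sigma}$, with alternating signs. Summing over translates gives
$$w_T(\sigma-s)+w_T(\sigma+s)=2\sum_\lambda\pm\frac{\cosh\lambda s\,\cosh\lambda(T-\sigma)}{\sinh\lambda T}.$$
Inserting this in (4.2) proves (4.3) and the statement on $\alpha_\lambda$.

Each of $e^{-2T}$, $e^{-2\lambda T}$ and $e^{-(\lambda-b)T}$ is a monomial in $p,q$. This proves the claim for $E$. It also shows that $\xi(\sigma)$ and $w_T(\sigma)$ are holomorphic in $(A,p,q)$, for $\sigma$ in any fixed compact set avoiding the poles. This proves the claim for $D(0)$.

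It remains to write $\langle\mathcal N\mathbf f,f_1\rangle$, for $f_1\in\mathcal B$, as an integral over a fixed compact set. Put $J(\sigma)=D(\sigma)f_1(\xi(\sigma))$, and fix a large $\sigma_1$. On the strip $\sigma_1\le\operatorname{Re}\sigma\le2T-\sigma_1$, the function $J$ is holomorphic and even about $T$. By (4.1),
$$J(\sigma+2\pi i)+J(\sigma-2\pi i)=2\cos(2\pi b)\,J(\sigma).$$
So $\big(\int_\sigma^{\sigma+2\pi i}+\int_\sigma^{\sigma-2\pi i}\big)J$ is a primitive of $-4\sin^2(\pi b)J$ which vanishes at $T$. Therefore
$$\int_0^TJ=\int_0^{\sigma_1}J+\frac1{4\sin^2\pi b}\Big(\int_{\sigma_1}^{\sigma_1+2\pi i}+\int_{\sigma_1}^{\sigma_1-2\pi i}\Big)J.$$
The same identity holds for $T=\infty$, and the claim follows. ∎

### 4.4 The full equation

By Lemma 4.1, $\mathcal N\mathbf f$ solves (3.6) when $f=\psi+\mathcal K\mathcal N\mathbf f$. We prescribe $E\mathbf f$ instead of the mass, and so we introduce
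$$\mathcal A\mathbf f=\big(E\mathbf f,\ f-\mathcal K\mathcal N\mathbf f\big).$$
For $u<u^*$ we have $\mu=\mathcal N\mathbf f_\mu$, where $\mathbf f_\mu=(u,-V+\mathcal K\mu)$ satisfies $\mathcal A\mathbf f_\mu=(0,-V)$.

**Proposition 4.4.** *The operator $\mathcal A$ is invertible near $(A^*,0,0)$. For $u$ close to $u^*$, the quantities $A$ and $\mathbf f_\mu$ are given by convergent power series in $(p,q)$. In particular, so is $u$.*

**Proof.** By Montel's theorem, $\mathcal A$ is a compact perturbation of the identity. Suppose that $\mathcal A\mathbf f=0$ at $(A^*,0,0)$. Then $\nu=\mathcal N\mathbf f$ solves (3.6) on the critical cut with $\psi=0$.

Since $\alpha_b(\mathbf f)=0$, formula (4.3) shows that the density of $\nu$ in $\xi$ is $O(\xi^{1-b})$ at $0$. So its density in $\vartheta$ is continuous and vanishes at $\vartheta=0$. Lemma 3.2 gives $\nu=0$, and hence $\mathbf f=0$. This proves invertibility.

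The parameter $A$ is determined by the remaining condition $D(0)=0$ on $\mathcal A^{-1}(0,-V)$. We compute the derivative of this condition at a subcritical point. By (3.12), under the constraint $de_+=0$,
$$de_-=cM_-\,da_-+\frac{e_-(\phi)}{e_+(\phi)}\,cM_+\,da_+.$$
Vary $A$ at fixed $T$, and let $u\uparrow u^*$. Then $\partial_Aa_+\to0$, while $\partial_Aa_-$ has a nonzero limit. The factor relating $e_-$ to $D(0)$ has a finite nonzero limit. By (3.10) and $M_-^*>0$, we get $\partial_AD(0)\neq0$ at $(A^*,0,0)$. The implicit function theorem concludes the proof. ∎

Put $\mathbf f_\circ=(m_\circ,f_\circ)=\mathcal A^{-1}(1,0)$ and $\phi_\circ=\mathcal N\mathbf f_\circ$. Let $-\Lambda(\psi)$ be the mass component of $\mathcal A^{-1}(0,\psi)$. All of these are holomorphic in $(p,q)$. For $u<u^*$ we have $m_\circ>0$ and
$$\phi=\phi_\circ/m_\circ,\qquad \mathcal G\psi=\mathcal N\mathcal A^{-1}(0,\psi)+\Lambda(\psi)\,\phi.\tag{4.4}$$
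In particular $e_+(\mathcal G\psi)=\Lambda(\psi)e_+(\phi)$.

We define $\beta'=b$ if $m_\circ^*>0$, and $\beta'=-b$ if $m_\circ^*=0$. In the second case, $\phi_\circ^*$ gives a positive eigenvector of $\mathsf M^*$ with eigenvalue $1$, so strict convexity fails.

For $\ell\ge1$ we have
$$\langle\phi_\circ^*,x^\ell\rangle>0,\qquad \Lambda^*(x^\ell)>0.\tag{4.5}$$
The first inequality follows from the proof of Lemma 3.2. The second quantity is nonnegative by (3.10). If it vanished, $\mathcal N\mathcal A^{-1}(0,x^\ell)$ would be a solution with mass $0$ and $\alpha_b=0$, contradicting Lemma 3.2.

## 5 The planar exponents

Put $\delta=a_+^*-a_+\approx e^{-T}$ and $\sigma=T-\tau$. For bounded $\tau$ we have $a_+^*-x=\delta(\cosh\tau+o(1))$, together with derivatives. Comparing $\tau$ with $\vartheta$ at the edge gives
$$e_+(\nu)\sim\pi\sqrt{2c/\delta}\;D_\nu(T),\qquad e_+(\phi_\circ)\approx\delta^{b-1/2},\qquad M_+\approx\delta^{-3/2}D_\mu''(T).\tag{5.1}$$

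### 5.1 The perimeter

**Proposition 5.1.** *There is $\beta\in\{\pm b\}$ such that the density of $\mu^*$ is $\approx\xi^{1+\beta}$ at $\xi=0$. Locally uniformly in $\tau\in\mathbb C$, with $C>0$,*
$$\delta^{-2-\beta}D_\mu(T-\tau)\longrightarrow C\sinh\big((1+\beta)\tau\big)\sinh\tau.\tag{5.2}$$

**Proof.** Write $\alpha_\lambda=\alpha_\lambda(\mathbf f_\mu)$, so that $\alpha_b^*=0$. If $\lambda$ is the first index with $\alpha^*_\lambda\neq0$, then $\alpha_\lambda^*>0$ and the density is $\approx\xi^{\lambda-1}$. By (3.5), $\lambda\le5/2$. Thus $\lambda=2+\beta$ with $\beta=\pm b$.

Since $D_\mu(T)=0$, formula (4.3) becomes
$$D_\mu(T-\tau)=\sum_{\lambda>b}\frac{\alpha_\lambda}{2\sinh\lambda T}\,(\cosh\lambda\tau-\cosh b\tau).\tag{5.3}$$
The term $\lambda=2+\beta$ gives the right side of (5.2). This settles the case $\beta=-b$.

If $\beta=b$, we must also show that $\alpha_{2-b}=o(\delta^{2b})$. Put $\Sigma=\int_u^{u^*}du/m_\circ$. We have $\partial_u\mathbf f_\mu=\mathbf f_\circ/m_\circ$ and $\partial_ua_-=O(1/m_\circ)$. Also, the $\xi$-coordinate of $a_-$ is $A+O(\delta^2)$. Hence Lemma 4.3 gives
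$$\alpha_{2-b}=O(\Sigma+\delta^2).$$
By Lemma 3.3 and (5.1),
$$du/m_\circ\approx\delta^{-1-b}D_\mu''(T)\,da_+.$$

From (5.3), $D''_\mu(T)=O(\delta^{2-b})$. So $\Sigma$ and $\alpha_{2-b}$ are $O(\delta^{2-2b})$. Since $2-2b\ge2b$, formula (5.3) now gives $D''_\mu(T)=O(\delta^{2+b})$. Repeating the argument, we get $\alpha_{2-b}=O(\delta^2)$. ∎

Since $|a_-^*|<a_+^*$, taking moments proves Theorem 2.1(i), with $a=a_+^*$. We also obtain $M_+\approx\delta^{\beta+1/2}$.

### 5.2 The volume

Call a function of $T$ *tame* if it is a quotient of convergent power series in $e^{-bT}$ and $e^{-(1-b)T}$. A nonzero tame function is asymptotic to a multiple of a real power of $e^{-T}$, uniformly as $\operatorname{Re}T\to\infty$. So, for tame functions, $\asymp$ implies $\approx$, and real asymptotics extend to complex $T$.

By Proposition 4.4, the quantities $\delta$, $m_\circ$, $F_\ell$, $F^0_{\ell,\ell'}$ and $\varepsilon=1-u/u^*$ are tame, as are their derivatives.

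**Proposition 5.2.** *We have $(\beta,\beta')\neq(-\frac12,\frac12)$. For $X=\partial_uF_\ell$ and for $X=F^0_{\ell,\ell'}$,*
$$m_\circ\approx\delta^{b-\beta'},\qquad \varepsilon\approx\delta^{2+\beta-\beta'},\qquad \partial_uX\approx\varepsilon^{-1-\gamma}.$$

**Proof.** Write $X=\langle\nu,x^\ell\rangle$, with $\nu=\phi$ or $\nu=\mathcal Gx^{\ell'}$. As $u$ varies, Lemma 3.3 and (3.10) give
$$\frac{dX}{da_+}=\frac{e_+(\nu)\,e_+(\mathcal Gx^\ell)}{2c}\,(1+\varrho),\qquad|\varrho|\le\frac{M_+}{M_-}.\tag{5.4}$$
Since $M_+^*<M_-^*$, formulas (4.4), (4.5) and (5.1) give $dX/da_+\asymp\delta^{2b-1}/m_\circ^2$.

If $m_\circ^*=0$, take $X=\partial_uF_\ell\approx1/m_\circ$. Then $-d(1/X)/da_+\asymp\delta^{2b-1}$, so $m_\circ\asymp\delta^{2b}$. Thus the first estimate holds in both cases. The second follows from
$$\frac{du}{da_+}=\frac{cM_+m_\circ}{e_+(\phi_\circ)}\approx\delta^{1+\beta-\beta'}.$$
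Dividing, we obtain $\partial_uX\approx\delta^{2\beta'}/\varepsilon$, which is the third.

Suppose that $(\beta,\beta')=(-\frac12,\frac12)$. Then $p=q=e^{-T}$, and $u$ and $a_\pm$ are holomorphic in $p$, with $\varepsilon\approx p$. So $c^2$ is holomorphic at $u^*$, contradicting Pringsheim's theorem. ∎

We now extract coefficients. For a suitable constant $C$, uniformly in a right half-plane,
$$-\frac{\ln(\varepsilon/C)}{2+\beta-\beta'}=T+o(1).$$
This map can be inverted on a half-plane. So every tame function continues, with the same asymptotics, to a slit neighborhood of $u^*$.

By (2.1), the behavior is repeated at the $\mathsf d$ points where $(u/u^*)^{\mathsf d}=1$. By Lemma 3.4, there is no other singularity on the circle. The transfer theorem [FS09, Ch. VI] turns a singular behavior $C\varepsilon^{-\mathsf e}$, with $\mathsf e>0$, into coefficients asymptotic to
$$\mathsf d\,C\,(u^*)^{-v}\,v^{\mathsf e-1}/\Gamma(\mathsf e)\tag{5.5}$$
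in the allowed residue class. Applied to $\partial_uX$, this proves Theorem 2.1(ii) for disks and cylinders.

## 6 Higher topologies

### 6.1 The recursion

Let $\omega^g_n=\sum_{\boldsymbol\ell}F^g_{\boldsymbol\ell}\prod_ix_i^{-\ell_i-1}dx_i$, with $dx_1dx_2/(x_1-x_2)^2$ added to $\omega_2^0$. We use the following result of [BEO15, §5.4]. For small $u>0$, these forms satisfy (2.2) with ramification points $z=\pm1$ and $\iota z=1/z$. Their $\iota$-invariant parts are holomorphic at these points.

An invariant holomorphic form vanishes at the ramification point, so the invariant parts do not contribute to the residues. From now on we keep only odd parts.

Iterating (2.2) expresses $F^g_{\boldsymbol\ell}$, for $2g-2+n>0$, as a finite sum of terms with $2g-2+n$ residues each. Every residue has a factor $1/\omega_1^0$ and three ends. The ends are joined by $3g-3+n$ copies of $\omega_2^0$, and the remaining $n$ ends carry the legs
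$$L_{\ell_i}=\frac1{2\pi i}\oint x^{\ell_i}\omega_2^0(x,\cdot).$$

The forms $\omega_1^0$ and $L_\ell$ are the Stieltjes transforms of $\mu$ and $\mathcal Gx^\ell$. The odd part of the Stieltjes transform of $\nu$ is $\sum_j\hat\nu_jz^jdz/z$. The odd part of $\omega_2^0$ is that of $dz\,dz'/(z-z')^2$, plus the Laurent series with coefficients $\frac14\sqrt{ij}\,((1-\mathsf M)^{-1}-1)_{ij}$.

The residues introduce only the denominators $c^2M_\pm$. By Lemma 3.4, $F^g_{\boldsymbol\ell}$ therefore continues holomorphically to every $u_0$ considered there.

### 6.2 Scaling of the initial data

We use the coordinate $\sigma$ at $a_-$, and $\theta=-i\tau$ at $a_+$. At $a_+$, the odd part of the Stieltjes transform of $D(\sigma)d\sigma$ is $\pi D(T-i\theta)d\theta$. By (5.2), (4.3) and (4.4), at this point,
$$\omega_1^0\sim C_1\delta^{2+\beta}\,\omega_1^{0*},\qquad L_\ell\sim C_2\,\Lambda^*(x^\ell)\,\delta^{\beta'}\,d\sin b\theta,\qquad C_1,C_2>0.\tag{6.1}$$
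At $a_-$, the form $\omega_1^0$ has a limit with exactly a double zero, and $L_\ell=O(\delta^{\beta'-b})$.

To describe $\omega_2^0$, put $G\psi=\mathcal N(0,\psi)$. The resolvent identity gives
$$\mathcal G=G+G\,(\mathcal K+\mathcal K\mathcal G\mathcal K)\,G.\tag{6.2}$$
Let $\tilde w(\sigma)=\cosh((1-b)\sigma)/\sinh\sigma$, so that
$$w(\sigma+i\pi)-w(\sigma-i\pi)=-2i\sin(\pi b)\,\tilde w(\sigma).$$
Taking the jump of $\partial_s\mathsf k$ across the cut, we find that $G$ contributes to the odd part of $\omega_2^0$ the form
$$-\tfrac12\big[\tilde w_T'(\sigma-\sigma')+\tilde w_T'(\sigma+\sigma')\big]d\sigma\,d\sigma'.\tag{6.3}$$
With both variables at $a_+$, this tends to the odd part of $\omega_2^{0*}$ for $\beta'=b$.

By (4.4), the kernel of $m_\circ(\mathcal K+\mathcal K\mathcal G\mathcal K)$ is bounded on $\Omega^2$ and holomorphic in $(p,q)$. By (4.3), each factor $G$ contributes $O(\delta^b)$ at $a_+$ and $O(1)$ at $a_-$. Hence
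$$\omega_2^0=O(\delta^{-jb})\quad\text{when }j\in\{0,1,2\}\text{ of its variables are at }a_-.\tag{6.4}$$
These formulas also show that all Taylor coefficients of the initial data are tame. So $F^g_{\boldsymbol\ell}$ is tame.

**Lemma 6.1.** *If $\beta>-\frac12$, the odd part of $\omega_2^0$ at $a_+$ tends to that of $\omega_2^{0*}$.*

**Proof.** If $\beta'=b$, the second term of (6.2) is $O(\delta^{2b})$, and we are done.

Let $\beta'=-b$. The symmetry of $\mathcal G$ and (4.4)–(4.5) give $\Lambda^*=\varkappa\,\phi_\circ^*$ with $\varkappa>0$. So $m_\circ\mathcal G\to\varkappa\,\phi_\circ^*\otimes\phi_\circ^*$. At criticality $G\mathcal K\phi_\circ^*=\phi_\circ^*$. By (5.1), the second term of (6.2) is therefore asymptotic to
$$\frac{\varkappa\,e_+(\phi_\circ)^2\,\delta}{2c\,m_\circ}\,\cos b\theta\,\cos b\theta'\,d\theta\,d\theta'.$$

Since $M_+\to0$, formula (5.4) with $X=\partial_uF_\ell$ shows that the prefactor is asymptotic to $\delta\,d\ln X/da_+$. This tends to $2b$, because $X$ is tame and $X\approx\delta^{-2b}$. On the other hand, changing $\beta'$ from $b$ to $-b$ in (2.3) adds $2b\cos(b(\theta-\theta'))\,d\theta\,d\theta'$, which has the same odd part. ∎

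### 6.3 Positivity of the universal constants

**Lemma 6.2.** *If $\beta>-\frac12$, then $\mathsf t_{g,n}>0$.*

**Proof.** Use the coordinate $\zeta=\sin(\theta/2)$ and the expansion
$$\sin(\rho\theta)=2\rho\sum_{k\ge0}\frac{\zeta^{2k+1}}{(2k+1)!}\prod_{j=0}^{k-1}\big((2j+1)^2-4\rho^2\big).$$
With $\rho=b$, it shows that $\sin b\theta$ has nonnegative coefficients. With $\rho=1+\beta\in(\frac12,\frac32]$, it gives
$$\omega_1^{0*}=-8(1+\beta)\,\zeta^2\Big(1-\sum_{k\ge1}y_k\zeta^{2k}\Big)d\zeta,\qquad y_k\ge0,\quad y_1>0.$$
So all even Laurent coefficients of $-d\zeta/\omega_1^{0*}$, from $\zeta^{-2}$ on, are positive.

For $\beta'=\frac12$, the odd part of $\omega_2^{0*}$ is that of $d\zeta\,d\zeta'/(\zeta-\zeta')^2$. For $\beta'=b$, one adds $\frac12[\Xi'(\theta-\theta')+\Xi'(\theta+\theta')]\,d\theta\,d\theta'$, where
$$\Xi(\theta)=\frac{\cos(\theta/2)-\cos((1-b)\theta)}{\sin\theta}=\int_0^\infty\frac{\cos\pi b\,\tanh\pi s}{\cosh\pi s-\cos\pi b}\,\sinh(s\theta)\,ds.$$
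This addition has nonnegative coefficients in $\theta,\theta'$, and hence in $\zeta,\zeta'$. So does the further term $2b\cos b\theta\cos b\theta'\,d\theta\,d\theta'$ needed for $\beta'=-b$.

On odd forms, $\iota$ produces a minus sign in (2.2), which cancels that of $\omega_1^{0*}$. By induction, the odd part of each stable $\omega_n^{g*}$ has nonnegative Laurent coefficients.

Its coefficient of $\prod_i\zeta_i^{-2}$ is positive. This is immediate for $(g,n)=(0,3)$ and $(1,1)$. It propagates through the term $\omega_2^0\,\omega_{n-1}^0$ of (2.2) when $g=0$, and through the term $\omega_{n+1}^{g-1}$ when $g\ge1$. ∎

### 6.4 End of the proof of Theorem 2.1

Suppose first that $\beta>-\frac12$. By (6.1) and (6.4), moving one residue from $a_+$ to $a_-$ multiplies the bound for a term by $\delta^{2+\beta-3b}$, which tends to $0$. So the terms with all residues at $a_+$ dominate. Lemmas 6.1 and 6.2 give
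$$F^g_{\boldsymbol\ell}\sim\mathsf t_{g,n}\,(C_1\delta^{2+\beta})^{2-2g-n}\prod_i\big(C_2\Lambda^*(x^{\ell_i})\,\delta^{\beta'}\big).$$
By Proposition 5.2, $\delta^{2(2+\beta)}\approx\varepsilon^{2-\gamma}$ and $\delta^{2+\beta-\beta'}\approx\varepsilon$. Therefore
$$F^g_{\boldsymbol\ell}\sim\mathsf t_{g,n}\,\kappa^{g-1}\Big(\prod_i\kappa_{\ell_i}\Big)\,\varepsilon^{-\mathsf e}.\tag{6.5}$$

The case $\beta=\beta'=-\frac12$ remains. There is no contact, $M_\pm^*>0$, and $m_\circ\approx\varepsilon^{1/2}$. Let $\varpi$ be the odd part of the Stieltjes transform of $\phi_\circ^*$. In the coordinate $z$, we have $m_\circ\omega_2^0\to\varkappa\,\varpi\otimes\varpi$ and $m_\circ L_\ell\to\Lambda^*(x^\ell)\varpi$, with $\varkappa>0$ as above.

So the residues decouple at leading order. Summed over the two edges, each gives the same factor $\mathsf v$. This is a positive multiple of $\sum_\pm e_\pm(\phi_\circ^*)^3/M^*_\pm$, which is positive by (3.10). Hence
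$$F^g_{\boldsymbol\ell}\sim c_{g,n}\,\mathsf v^{2g-2+n}\Big(\frac\varkappa{m_\circ}\Big)^{3g-3+n}\prod_i\frac{\Lambda^*(x^{\ell_i})}{m_\circ},$$
where $c_{g,n}>0$ counts the terms of the iterated recursion.

On the limit curve, $\omega_1^{0*}=-4\zeta^2d\zeta$, and $\omega_2^{0*}$ has the odd part of $d\zeta\,d\zeta'/(\zeta-\zeta')^2+4\,d\zeta\,d\zeta'$. By homogeneity in $\zeta$, a term contributes to $\mathsf t_{g,n}$ only if all its $3g-3+n$ propagators are $4\,d\zeta\,d\zeta'$. So $\mathsf t_{g,n}$ is given by a formula of the same shape, with the same $c_{g,n}$, and (6.5) holds again.

Since $F^g_{\boldsymbol\ell}$ is tame and has no other singularity on the circle, (5.5) completes the proof. ∎

## 7 The phase diagram and even models

### 7.1 Three lemmas

**Lemma 7.1.** *Let $P=0$, and let $x_1,x_2,\dots$ be the roots of $1-H(x,x_c)$. Then $\|\mathsf M^*\|\le\frac{\mathfrak n}2\sum_kx_c/|x_k|$.*

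**Proof.** Write $x_k=x(z_k)$ with $|z_k|\ge1$, so that $|x_k|\le x_c|z_k|$. Schur's test with the weights $j^{-1/2}$ gives
$$\|\mathsf M^*\|\le\sup_i\ i\sum_{j\ge1}\mathcal R_{ij}\le\sup_i\frac i2\big(\mathcal R(\cdot,x_c)\big)_i=\frac{\mathfrak n}2\sup_i\sum_kz_k^{-i}.\qquad∎$$

**Lemma 7.2.** *If $t=0$, $H=h(x+y)$, $P=\lambda xy$ and $\mathfrak n<2$, then $\beta<0$.*

**Proof.** Put $\xi=x_c-x$ and $\xi_\pm=x_c-a_\pm^*$. Write the density of $\mu^*$ as $\frac1{2\pi}M(\xi)\sqrt{(\xi-\xi_+)(\xi_--\xi)}$. For $u<u^*$, the function $M$ is the arcsine average of the divided difference of $x-U'(x)$. Passing to the limit $u\uparrow u^*$ gives
$$M(\xi)=1-\frac{\mathfrak n}{2\pi}\int_{\xi_+}^{\xi_-}\frac{M(\eta)}{\xi+\eta}\sqrt{\frac{(\eta-\xi_+)(\xi_--\eta)}{(\eta+\xi_+)(\xi_-+\eta)}}\,d\eta.$$

Suppose that $\beta>0$. Then $M\approx(\xi-\xi_+)^{\beta+1/2}$, so $\tilde M=M/(\xi-\xi_+)$ is in $L^2$. Subtracting the equation at $\xi_+$, we get
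$$0\le\tilde M(\xi)\le\frac{\mathfrak n}{2\pi}\int\frac{\tilde M(\eta)\,d\eta}{\xi+\eta}.$$
By Hilbert's inequality, this operator has norm at most $\mathfrak n/2<1$. So $\tilde M=0$, which is absurd. ∎

Lemmas 7.1 and 7.2, together with Proposition 5.2, show that the fully packed triangular model $t=P=0$, $H=h(x+y)$ is dense, as found in [GK89].

**Lemma 7.3.** *Among odd models of bounded degree, $S^*$ and $c^*$ depend continuously on the weights. In particular, contact is a closed condition.*

**Proof.** Take a sequence of models converging to a given one, and fix $u<u^*$. Apply the implicit function theorem of Lemma 3.4 along $[0,u]$, with the weights as parameters. Near $0$, use the majorant of Lemma 3.1 instead. By Pringsheim's theorem, the radii of convergence eventually exceed $u$.

By Fatou's lemma, any limit point $(\bar S,\bar c)$ of the critical values satisfies $\bar S\ge S^*$ and $\bar c\ge c^*$. It also satisfies the three inequalities $a_+\le x_c$, $M_+\ge0$ (computed with $U^*$) and $\|\mathsf M\|\le1$.

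Since $(\beta,\beta')\ne(-\frac12,\frac12)$, at $(S^*,c^*)$ there is contact, or $M_+=0$, or $\mathsf M$ has a positive fixed vector. In each case, any increase of $S$ or $c$ violates the corresponding inequality. ∎

### 7.2 Proof of Theorem 2.2

(i) Take models converging to a dense one. For each of them, use the coordinate of Lemma 4.1 centered at its own $x_c$, with $\mathfrak n_*=\mathfrak n$, whether or not it has contact. By Lemma 7.3, the critical cuts have parameters $(A,p,q)$ tending to $(A^*,0,0)$.

The operators $\mathcal A$ converge in norm. So $m_\circ$ and $\alpha_{2-b}(\mathbf f_\mu)$, evaluated at the critical cuts, stay away from $0$.

Suppose that a model far enough along the sequence has no contact. Then (5.3) gives $M_+^*>0$, and (4.4) shows that $\partial_uF_\ell$ is bounded. Its exponents would be $(-\frac12,\frac12)$, which is excluded. So it has contact, and then it is dense.

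(ii) Rescaling $x$ and $u$ turns the weights of $(0,\lambda_2H)$ into $\lambda_2^{1-i-j}h_{ij}$. As $\lambda_2\to\infty$, these tend to the fully packed triangular model, and all roots in Lemma 7.1 but one tend to infinity. Fix a large $\lambda_2$. By (i), the model is dense for small $\lambda_1$. By Lemma 7.1, $\beta'>0$ for all $\lambda_1$.

As $\lambda_1\to\infty$, the inequality $M_+\ge0$ forces $a_+^*\to0$. Then there is no contact, and the class is pure gravity. At a boundary point of the dense set, there is contact by Lemma 7.3, and the model is not dense by (i). So it is dilute.

(iii) The model is dense for small $\lambda$ by (i). By Lemma 7.2 and the argument just given, it suffices to exclude contact for large $\lambda$.

With contact, $\mathsf M_{11}=\lambda c^2+C_0\le1$, where $C_0>0$ depends only on $\mathfrak n$. We have $F_1\le uS\le c^2S$. Using $M\le1$ in the notation of Lemma 7.2, equation (3.2) gives
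$$S=\lambda F_1+\mathfrak n\int\frac{d\mu(\eta)}{\sqrt{\eta(\eta+4c)}}\le(1-C_0)S+\frac{2\mathfrak nc}\pi.$$
Hence $\frac12=x_c=S+2c=O(\lambda^{-1/2})$, which fails for large $\lambda$. ∎

### 7.3 Proof of Theorem 2.3

For an even model, $S=0$, the function $U$ and the measure $\mu$ are even, and $M_-=M_+$. Lemmas 3.1 and 3.4 hold with these changes and the same proofs, in the space of even $U$.

Pass to the variable $X=x^2=2c^2+c^2(z^2+z^{-2})$. The image of $\mu$ lives on $[0,4c^2]$. It solves (3.6) with $\psi=-2V$, and with $\mathcal R$ replaced by
$$\tilde{\mathcal R}(X,Y)=\mathcal R(x,y)+\mathcal R(x,-y).$$
This series has nonnegative coefficients. It is holomorphic near $[0,x_c^2]^2$, except at the upper corner. There it equals $-\tilde{\mathfrak n}\ln(1-H(\sqrt X,\sqrt Y))$ plus a holomorphic function. Its matrix $\mathsf M$ is $(\mathsf M_{2i,2j})$, which has positive entries.

So §§3.2–3.3 and Sections 4–5 apply with $\tilde{\mathfrak n}$ in place of $\mathfrak n$, with one simplification: the left endpoint is fixed. In Proposition 4.4, the equation $D(0)=0$ is replaced by the condition that $\sigma=0$ correspond to $X=0$. This determines $A$ holomorphically in $pq$. All terms containing $da_-$ disappear, so $\varrho=0$ in (5.4). Propositions 5.1 and 5.2 and the transfer theorem give the result. ∎

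## 8 Conclusion

Two features of a loop model fix its possible critical behaviors: the positivity of its weights, and the coefficient of the logarithmic singularity in its tube series. The remaining data form a compact perturbation, which selects one of the seven classes and changes the non-universal constants. In particular, the power law for $F_\ell$ which is the starting point of the probabilistic study of gaskets and loop lengths [LGM11, BBG12a, CCM20] holds at every critical point covered by our theorems.

Several questions are not settled here.

- For $\mathfrak n=2$ (or $\tilde{\mathfrak n}=2$), our proof applies only without contact. With contact, logarithmic corrections are expected.
- For even models in higher genus, the odd modes of $\mathsf M$ contribute, and the planar series do not control them.
- Theorem 2.2 exhibits five of the seven classes. We have not constructed dual dilute or dual pure gravity points, and we have not proved that the dilute point in Theorem 2.2(ii) is unique.
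- For several colors, Lemma 4.1 would have to linearize several contacts at once.
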